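\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\F}{\mathfrak{F}}
\newcommand{\mfb}{\mathfrak{b}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\St}{S_{\mathrm{t}}}
\newcommand{\At}{A_{\mathrm{t}}}
\newcommand{\eqdef}{\stackrel{\scriptscriptstyle\rm def}{=}}

\newtheorem{mteo}{Theorem}
\newtheorem{mcoro}{Corollary}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{example}[teo]{Example}
\newtheorem{remark}[teo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Volume-expanding iterated function systems]{Volume-expanding iterated function systems:\\ finiteness of attractors and stable ergodicity}
\author{Claude}
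\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider iterated function systems with probabilities formed by $k\ge1$ maps of class $C^r$, $2\le r\le\infty$, in any dimension. Our only hyperbolic-like hypothesis is that the maps expand volume on average.

We prove that an open and dense set of these systems has finitely many ergodic absolutely continuous stationary measures, that the chaos game started at Lebesgue almost every point yields the support of one of them, and that the Markov operator converges exponentially fast on regular densities, up to a period. The measure is unique and the period is one for an open and dense set of the systems in which some composition has a global sink, and also for an open and dense set of the conservative ones.

The case of a single map is included. It gives the finiteness part of Palis' conjecture for volume-expanding maps. It also shows that stable ergodicity and exponential mixing are open and dense among all non-invertible volume-preserving $C^r$ maps of a closed manifold. No partial hyperbolicity or domination is assumed.
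\end{abstract}

\maketitle

\section{Introduction}

An iterated function system (IFS) with probabilities consists of self-maps $T_1,\dots,T_k$ of a compact space and a Bernoulli measure $\mfb$ on $\Sigma_k^+=\{1,\dots,k\}^{\mathbb N}$ with positive weights $p_1,\dots,p_k$. Its statistics are governed by the \emph{Markov operator}
\[
\mathfrak T\mu\eqdef\sum_{i=1}^k p_i\,T_{i*}\mu,
\]
whose fixed points are the \emph{stationary measures}. For contractions, Hutchinson \cite{Hu} obtained a single attractor carrying a single stationary measure. The basic problem of the non-hyperbolic theory is to decide how much of this survives when contraction and expansion coexist.

Matias and D\'\i az \cite{MD} call $\xi\in\Sigma_k^+$ \emph{weakly hyperbolic} if the images of the maps $T_{\xi_0}\circ\dots\circ T_{\xi_n}$ shrink to a point. These sequences form a set $\St$, and the limit points form the \emph{target set} $\At$. For injective interval maps without a common fixed point, they show that $\St\neq\emptyset$ forces $\mfb(\St)=1$. The Markov operator is then asymptotically stable and its stationary measure has support $\overline{\At}$. They view this as an instance of the principle of Pugh and Shub \cite{PS} that a small amount of hyperbolicity should produce statistical stability. Their theorem, like the later ones in \cite{Ma,BM}, rests on the contraction of typical compositions.

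Here we treat, in every dimension, systems whose typical compositions stretch and overlap. We take smooth maps with a trapping region $U$, write $JT_i=|\det DT_i|$, and assume only that
\begin{equation}\label{e.volume}
\sum_{i=1}^k p_i\,\max_{\overline U}\frac1{JT_i}<1 .
\end{equation}
We say that such an IFS is \emph{volume-expanding}. Its maps may have saddles and homoclinic tangencies, some of them may be contractions, and no cone field need be invariant. One always has $\mfb(\St)=0$, see Remark~\ref{r.null}. We prove the following, for a fixed number of maps and in the $C^r$ topology for every $2\le r\le\infty$.
\begin{itemize}
\item An open and dense set of volume-expanding IFSs has finitely many ergodic absolutely continuous stationary measures, and these describe almost every random orbit (Theorem~\ref{mt.finite}).
\item Among the systems in which some composition has a global sink, an open and dense set is asymptotically stable on densities, at an exponential rate (Theorem~\ref{mt.sink}).
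\item The same holds among volume-preserving systems with at least one non-invertible map (Theorem~\ref{mt.conservative}).
\end{itemize}

The proofs do not need the randomness of $\mfb$, and the strongest consequences concern $k=1$. Palis \cite{Pa} conjectured that a dense set of maps has finitely many attractors, with physical measures whose basins cover almost every point. We obtain this on an open and dense set of the maps with $|\det DT|>1$. Pugh and Shub conjectured that stable ergodicity is dense among conservative partially hyperbolic diffeomorphisms, and KAM theory shows that for diffeomorphisms some such hypothesis is necessary. We find that for non-invertible maps no hypothesis is needed (Corollary~\ref{mc.single}).

\medskip

Let us compare with earlier work. Absolutely continuous invariant measures exist when all directions are expanded, uniformly \cite{KS} or not \cite{ABV}. When only the volume is expanded, Tsujii \cite{T1} obtained them for generic skew products of solenoidal type, see also \cite{AGT}. He then proved the finiteness of physical measures for generic partially hyperbolic surface endomorphisms of high regularity \cite{T2}. These arguments are based on the transversality of unstable cones. Andersson, Carrasco, and Saghin \cite{ACS} constructed stably ergodic endomorphisms of $\mathbb T^2$ with no dominated splitting.

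The work closest to ours is \cite{T3}. There Tsujii introduced the open class of \emph{virtually expanding} covering maps, proved that their transfer operators are quasi-compact on a Sobolev space, and gave partially hyperbolic examples. Our main step is to prove that virtual expansion is dense among all volume-expanding systems (Theorem~\ref{mt.virtual}). For random conservative diffeomorphisms a similar role is played by coexpansion on average \cite{DD,DDZ}, which in \cite{Po,ES} is produced by adding many maps. An IFS of diffeomorphisms never satisfies \eqref{e.volume}.

The idea is as follows. Virtual expansion asks that a certain weighted sum over the backward orbits of a covector be small for \emph{every} covector. Volume expansion makes this sum small \emph{on average}. We perturb the maps at random, independently in many tiny balls. If a backward orbit visits one of these balls exactly once, that visit randomises the covector and the averaged bound applies to the rest of the orbit. If it has no such visit, it makes many loops, and loops have small weight. In this way the growth rate of the sum drops by an amount that does not shrink with the size of the perturbation. Independent small-scale perturbations combined with a union bound were used by Moreira and Yoccoz \cite{MY}. Lowering a semicontinuous growth rate is the strategy of the Ma\~n\'e--Bochi theorem \cite{Bo}.

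\medskip

Section~\ref{s.statements} contains the definitions and the statements. Theorem~\ref{mt.virtual} is proved in Section~\ref{s.density}, Theorem~\ref{mt.finite} in Section~\ref{s.measures}, and Theorems~\ref{mt.sink} and~\ref{mt.conservative} in Section~\ref{s.stability}. Section~\ref{s.examples} gives examples.

\section{Precise statement of results}\label{s.statements}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $d$ and total volume one, and $U\subset M$ is a non-empty open set, possibly $M$ itself. We fix $k\ge1$, the weights $p_i$, and $r\in\{2,3,\dots,\infty\}$. Let $\cV^r$ be the open set of those $\F=(T_1,\dots,T_k)\in C^r(M,M)^k$ that satisfy $T_i(\overline U)\subset U$ for all $i$ and \eqref{e.volume}. For a word $w=w_1\dots w_n$ we write $T_w=T_{w_n}\circ\dots\circ T_{w_1}$ and $p_w=p_{w_1}\cdots p_{w_n}$.

\subsection{Attractors and stationary measures}

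On densities $\psi\in L^1(U)$, extended by zero, the Markov operator acts as
\[
\cL\psi(x)\eqdef\sum_{i=1}^k\ \sum_{y\in U,\ T_i(y)=x}\frac{p_i\,\psi(y)}{JT_i(y)} .
\]
For $0<s<1/2$, let $H^s$ be the space of those $\psi\in L^2(M)$ that vanish outside $U$ and satisfy
\[
[\psi]^2\eqdef\iint_{M\times M}\frac{|\psi(x)-\psi(y)|^2}{d(x,y)^{d+2s}}\,dx\,dy<\infty .
\]
We give it the norm $\|\psi\|_{H^s}=[\psi]+\|\psi\|_1$. The random orbit of $x$ is $x_{n,\xi}\eqdef T_{\xi_n}\circ\dots\circ T_{\xi_0}(x)$.

\begin{mteo}\label{mt.finite}
Every IFS in an open and dense subset of $\cV^r$ has the following properties, for some $s\in(0,1/2)$.
\begin{enumerate}
\item Its ergodic absolutely continuous stationary measures on $U$ form a non-empty finite set $\{\mu_1,\dots,\mu_l\}$. Their densities belong to $H^s$.
\item For Lebesgue almost every $x\in U$ and $\mfb$-almost every $\xi$ there is $j$ such that
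\[
\frac1n\sum_{t<n}\delta_{x_{t,\xi}}\to\mu_j
\qquad\text{and}\qquad
\bigcap_{n\ge0}\overline{\{x_{t,\xi}\colon t\ge n\}}=\supp(\mu_j).
\]
\item There are $\kappa\ge1$, $C>0$, $\lambda<1$, and a finite rank projection $\Pi$ such that $\|\cL^{\kappa n}\psi-\Pi\psi\|_{H^s}\le C\lambda^n\|\psi\|_{H^s}$ for all $\psi\in H^s$ and $n\ge0$.
\end{enumerate}
\end{mteo}

Each set $\supp(\mu_j)$ is a fixed point of the Barnsley--Hutchinson operator $A\mapsto\bigcup_iT_i(A)$. By item (2) these sets are the attractors seen by the probabilistic chaos game. We do not claim that they attract whole neighbourhoods.

\subsection{Asymptotic stability}

We call $\F$ \emph{exponentially stable} if item (3) holds with $\kappa=1$ and $\Pi\psi=g\int\psi$ for a probability density $g$. Then $\mathfrak T^n\nu\to\mu\eqdef g\,\vol$ in total variation for every absolutely continuous probability $\nu$ on $U$. Singular measures have to be left out, because for $k=1$ every periodic orbit carries a stationary measure.

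We say that $\F$ \emph{has a global sink} if some $T_w$ has a hyperbolic attracting fixed point $b$ with $\bigcap_nT_w^n(\overline U)=\{b\}$. This is an open condition. It provides a periodic weakly hyperbolic sequence for the IFS on $\overline U$, so the next result is a counterpart of \cite[Theorem 4]{MD}.

\begin{mteo}\label{mt.sink}
Among the IFSs in $\cV^r$ that have a global sink, an open and dense subset consists of exponentially stable ones. For a dense subset of these, $\supp(\mu)=\overline{\At}$.
\end{mteo}

Suppose now that $U=M$. A map $T$ \emph{preserves volume} if $T_*\vol=\vol$. In that case $\vol(T(A))\ge\vol(A)$ for all compact $A$, so $JT\ge1$ and $T$ is a covering map. Moreover $\sum_{T(y)=x}1/JT(y)=1$, so $JT>1$ everywhere unless $T$ is invertible. Hence $\cV^r$ contains the set $\cV^r_{\vol}$ of all $k$-tuples of volume-preserving $C^r$ maps at least one of which is not invertible.

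\begin{mteo}\label{mt.conservative}
If $d\ge2$, an open and dense subset of $\cV^r_{\vol}$ consists of exponentially stable IFSs.
\end{mteo}

For $k=1$, Theorems~\ref{mt.finite} and \ref{mt.conservative} give the following.

\begin{mcoro}\label{mc.single}
Let $2\le r\le\infty$.
\begin{enumerate}
\item An open and dense set of the $C^r$ maps with $T(\overline U)\subset U$ and $|\det DT|>1$ on $\overline U$ has finitely many physical measures in $U$. They are absolutely continuous and their basins cover almost all of $U$.
\item If $d\ge2$, an open and dense set of the non-invertible volume-preserving $C^r$ maps of $M$ consists of ergodic maps. For each of them there are $C>0$ and $\lambda<1$ such that
\[
\Big|\int(\phi\circ T^n)\,\psi-\int\phi\int\psi\Big|\le C\lambda^n\|\phi\|_{L^\infty}\|\psi\|_{C^1}.
\]
\end{enumerate}
\end{mcoro}

\subsection{Virtual expansion}

Let $X$ be the unit cotangent bundle of $M$, with its normalised Liouville measure $dz$. A \emph{cut-off} for $\F\in\cV^r$ is a smooth function $\chi\colon M\to[0,1]$, equal to $1$ near $\overline U$, whose support contains no critical point of any $T_i$. Fix a cut-off and $s\in(0,1/2)$.

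A \emph{step} from $z=(x,\eta)\in X$ is a pair $(i,y)$ with $T_i(y)=x$ and $\chi(y)>0$. It leads to the state $(y,\eta'/|\eta'|)$, where $\eta'=DT_i(y)^*\eta$, and its \emph{weight} is
\[
\frac{p_i\,\chi(y)}{JT_i(y)\,|\eta'|^{2s}} .
\]
A \emph{path} of length $n$ is a succession of $n$ steps, and its weight is the product of their weights. Its base points $y_0=x,y_1,\dots,y_n$ form a backward orbit. Let $Z_n(z)$ be the total weight of the paths of length $n$ from $z$. The sequence $\max Z_n$ is submultiplicative, so we can define
\[
P(\F)\eqdef\lim_{n\to\infty}\frac1n\log\max Z_n=\inf_{n\ge1}\frac1n\log\max Z_n .
\]
Each $Z_n$ depends continuously on $\F$ in the $C^1$ topology. Hence $P$ is upper semicontinuous.

\begin{defi}
An IFS $\F\in\cV^r$ is \emph{virtually expanding} if $P(\F)<0$ for some choice of $\chi$ and $s$.
\end{defi}

For $k=1$ and $U=M$ this is the condition of \cite{T3}.

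\begin{mteo}\label{mt.virtual}
The virtually expanding IFSs form a $C^1$-open and $C^r$-dense subset of $\cV^r$. If $d\ge2$, the same holds in $\cV^r_{\vol}$.
\end{mteo}

\subsection{Preliminaries: local perturbations}\label{ss.local}

Fix a finite atlas in which the volume is Lebesgue measure. By translating its charts we get a chart centred at each $c\in M$, with uniform size and uniform bounds on the derivatives. Let $\mathfrak a$ be the space of divergence-free affine vector fields on $\mathbb R^d$.

For a small $\rho>0$ and $\omega\in\mathfrak a$ there is a smooth vector field on $M$, linear in $\omega$, that equals $\omega$ on $B(c,3\rho)$ in the chart and is supported in $B(c,(K-1)\rho)$. Here $K$ depends only on $M$. For $d=1$ we multiply $\omega$ by a bump function of scale $\rho$. For $d\ge2$ we multiply instead the radial primitive of the closed form $\iota_\omega(dx_1\wedge\dots\wedge dx_d)$ by such a function, so that the resulting field is divergence-free. In both cases its $C^q$ norm is at most $C_q|\omega|\rho^{-q}$.

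We denote by $g_{c,\omega}$ the time-one map of this field. It preserves volume if $d\ge2$, and it moves points by $O(|\omega|)$. If $|\omega|\le\rho^{q+1}$ with $q\ge2$, then it is $O(\rho)$-close to the identity in $C^q$, and on $B(c,2\rho)$ it is the affine map $\exp\omega$.

\section{Density of virtual expansion}\label{s.density}

In this section we prove Theorem~\ref{mt.virtual}. Openness follows from the semicontinuity of $P$, so we fix $\F_*\in\cV^r$ and look for virtually expanding systems close to it.

\subsection{Two consequences of volume expansion}\label{ss.two}

By \eqref{e.volume} and Jensen's inequality, there are a compact neighbourhood $\Delta$ of $\overline U$, numbers $s\in(0,1/2)$ and $\gamma>0$, and a $C^1$-open neighbourhood $\mathcal N$ of $\F_*$ on which
\begin{equation}\label{e.gamma}
\sum_ip_i\max_\Delta\frac{\|(DT_i)^{-1}\|^{2s}}{JT_i}\le e^{-\gamma},
\qquad
\sum_ip_i\max_\Delta\,(JT_i)^{-2s/d}\le e^{-\gamma}.
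\end{equation}
We fix this $s$ and a cut-off supported in the interior of $\Delta$. After shrinking $\mathcal N$, we choose $L\ge2$ and $\delta>0$ such that, throughout $\mathcal N$, we have $Z_1\le L$, each $T_i$ is $L$-Lipschitz, and each $T_i$ is injective on $B(y,3\delta)$ for all $y\in\Delta$.

\begin{lema}\label{l.two}
For every IFS in $\mathcal N$ and every $l\ge1$ the following hold.
\begin{enumerate}
\item The paths of length $l$ from a given state whose last base point lies in a given closed ball of radius $\delta L^{-l}$ have total weight at most $e^{-\gamma l}$.
\item $\int_XZ_l\,dz\le e^{-\gamma l}$.
\end{enumerate}
\end{lema}

\begin{proof}
If two paths as in (1) use the same letters, their base points stay within $2\delta$ of each other. As they start together, local injectivity shows that they coincide. So each word contributes at most one path, and (1) follows from the first inequality in \eqref{e.gamma}.

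For an invertible matrix $A$, computing the volume of $\{v\colon|Av|\le1\}$ in polar coordinates gives $\int|A\eta|^{-d}d\eta=|\det A|^{-1}$, where $d\eta$ is the uniform probability on the unit sphere. Since $2s<d$, Jensen's inequality yields $\int|A\eta|^{-2s}d\eta\le|\det A|^{-2s/d}$. Let $\Delta_w$ be the set of $y$ with $T_{w_1\dots w_t}(y)\in\Delta$ for $0\le t<l$. The change of variables $x=T_w(y)$ cancels the Jacobians in the weights and gives
\[
\int_XZ_l\,dz\le\sum_{|w|=l}p_w\int_{\Delta_w}\int|DT_w(y)^*\eta|^{-2s}d\eta\,dy
\le\sum_{|w|=l}p_w\int_{\Delta_w}(JT_w)^{-2s/d}\,dy .
\]
The second inequality in \eqref{e.gamma} now gives (2).
\end{proof}

\subsection{Unicyclic IFSs}

A finite set $F\subset M$ spans a directed graph, with one edge from $y$ to $T_i(y)$ for each pair $(i,y)$ such that $y\in F$ and $T_i(y)\in F$. We call $\F$ \emph{unicyclic} if this graph has at most $\#F$ edges whenever $F$ contains no critical point of any $T_i$. If such a graph is connected, it then has at most one cycle, and every closed directed walk in it winds around that cycle. For $k=1$ the condition always holds.

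\begin{lema}\label{l.residual}
Unicyclic IFSs are residual in $\cV^r$ and, if $d\ge2$, in $\cV^r_{\vol}$.
\end{lema}

\begin{proof}
Fix $j\ge1$ and a system of $V+1$ equations $T_i(y_\alpha)=y_\beta$ in unknowns $y_1,\dots,y_V$, with distinct pairs $(i,\alpha)$. There are countably many such choices. Consider the IFSs having no solution in which all mutual distances and all the numbers $JT_i(y_\alpha)$ are at least $1/j$. They form an open set, and it suffices to prove that it is dense.

Replace each $T_i$ by $T_i\circ h_i$, where $h_i$ is a composition of finitely many maps $g_{c,\omega}$, with $\rho\ll1/j$, a $\rho$-dense set of centres, and independent small parameters. Near the tuples under consideration, the left-hand sides of the equations depend submersively on the parameters. So the pairs (parameter, solution) lie in a $C^1$ submanifold of codimension $d(V+1)>dV$. Its projection to the parameter space has measure zero.
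\end{proof}

\begin{lema}\label{l.short}
Let $\F\in\mathcal N$ be unicyclic and let $R\ge2$. There is $\rho_0>0$ with the following property for all IFSs close enough to $\F$. Let $y_{-R},\dots,y_{3R}\in\Delta$ be a backward orbit. Suppose that for each $0\le t\le2R$ there is $t'$ with $0<|t-t'|<R$ and $d(y_t,y_{t'})\le\rho_0$. Then $d(y_0,y_l)\le\delta L^{-l}$ for some $R\le l\le2R$.
\end{lema}

\begin{proof}
Otherwise a passage to the limit gives a backward orbit of $\F$ in which the returns $y_t=y_{t'}$ are exact, but $y_l\ne y_0$ for all $R\le l\le2R$. Its points span a connected graph. Each of $y_0,\dots,y_{2R}$ lies on a closed directed walk of length less than $R$. Hence all of them lie on the unique cycle, whose length is less than $R$. An edge between two of these points belongs to the cycle, because a chord would create a second cycle. So the orbit winds around the cycle from time $0$ to time $2R$. Some multiple $l$ of the length of the cycle lies in $[R,2R]$, and then $y_l=y_0$, a contradiction.
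\end{proof}

\subsection{Proof of Theorem~\ref{mt.virtual}}

The theorem is a consequence of the next proposition, which is proved in Section~\ref{ss.drop}.

\begin{prop}\label{p.drop}
For each integer $q\ge2$ there is $c_q>0$, depending only on $q,d,\gamma$, and $L$, with the following property. Let $\F\in\mathcal N$ be unicyclic with $P(\F)\ge0$. Then there are smooth diffeomorphisms $h$, arbitrarily $C^q$-close to the identity and volume-preserving if $d\ge2$, such that
\[
P(T_1\circ h^{-1},\dots,T_k\circ h^{-1})\le P(\F)-c_q .
\]
\end{prop}

Every neighbourhood of $\F_*$ in $\cV^r$, or in $\cV^r_{\vol}$, contains a neighbourhood $\mathcal U\subset\mathcal N$ that is $C^q$-open for some finite $q$ with $2\le q\le r$. Suppose that $P_*\eqdef\inf_{\mathcal U}P\ge0$. The set of $\F\in\mathcal U$ with $P(\F)<P_*+c_q$ is open and non-empty, so it contains a unicyclic IFS by Lemma~\ref{l.residual}. Proposition~\ref{p.drop} then gives an element of $\mathcal U$ with $P<P_*$, which is absurd. Thus $P_*<0$ and the theorem follows. \qed

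\subsection{Proof of Proposition~\ref{p.drop}}\label{ss.drop}

Write $P=P(\F)$. Fix an integer $\Lambda$ with
\begin{equation}\label{e.Lambda}
\gamma(\Lambda-3)>\big(2+4d(q+1)\big)\log L,
\end{equation}
and put $c_q=\gamma/(20\Lambda)$ and $\epsilon=c_q/2$. By submultiplicativity and continuity there is $C_\epsilon\ge1$ such that
\begin{equation}\label{e.apriori}
\max Z_l\le C_\epsilon\,e^{(P+\epsilon)l}\qquad\text{for all }l\ge0,
\end{equation}
for every IFS in a $C^1$-neighbourhood of $\F$. Let $m$ be a large integer and set
\[
n=\Lambda m,\qquad\rho=L^{-2m},\qquad a=\rho^{q+1}.
\]
Constants denoted by $C$ do not depend on $m$. We assume that $(K+2)\rho\le\delta L^{-m}$.

\subsubsection{The random perturbation}

Let $\mathcal C$ be a maximal $\rho$-separated subset of $M$. We call its points \emph{sites}. Choose independent variables $\omega_c$, $c\in\mathcal C$, uniformly distributed in the ball of radius $a$ of $\mathfrak a$. Split $\mathcal C$ into a bounded number of classes so that the balls $B(c,K\rho)$ of each class are disjoint. Let $h$ be the composition of all the maps $g_{c,\omega_c}$, taken class by class.

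The map $h$ and its partial compositions are $O(\rho)$-close to the identity in $C^q$ and move points by $O(a)$. Thus, for large $m$, Lemmas~\ref{l.two} and \ref{l.short} and inequality \eqref{e.apriori} apply to $\F^\omega\eqdef(T_i\circ h^{-1})_i$ for all values of $\omega=(\omega_c)$. From now on paths and weights refer to $\F^\omega$.

A step of $\F^\omega$ first follows an inverse branch of some $T_i$ to a point $y^-\in\Delta$, and then applies $h$. We say that the step \emph{involves} the sites in $B(y^-,K\rho)$. There are at most $K'$ of them, where $K'$ depends only on $M$. Its \emph{main site} is the site nearest to $y^-$, with ties broken by a fixed ordering. Given the previous state, $i$, and $y^-$, the following hold.
\begin{itemize}
\item[(i)] The new state and the weight of the step depend only on the variables of the sites involved.
\item[(ii)] If all variables except that of the main site are fixed, then the law of the new state has density at most $Ca^{-2d}$ with respect to $dz$.
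\end{itemize}
Property (i) holds because $a\ll\rho$. For (ii), note that the factor of the main site $c$ acts on the current point as $\exp\omega_c$. The Lie algebra $\mathfrak a$ acts infinitesimally transitively on pairs formed by a point and a cotangent direction. So the result depends on $\omega_c$ through a submersion, with uniform bounds, onto a space of dimension $2d-1$. The later factors are $C^2$-close to the identity and distort $dz$ by a bounded amount.

A step of a path of length $n$ is \emph{lonely} if its main site is involved in no other step of that path. We write
\[
Z_n=Z'+Z'',
\]
where $Z'$ is the total weight of the paths whose $t$-th step is lonely for some $m<t\le2m$, and $Z''$ is that of the remaining paths.

\subsubsection{Paths with a lonely step}

Put $\beta\eqdef m\,C_\epsilon^2\,e^{(P+\epsilon)n-\gamma m}$ and $c_0=4^{-K'}$.

\begin{lema}\label{l.lonely}
For large $m$ and every $z\in X$, the probability that $Z'(z)>n^3\beta$ is at most $e^{2-c_0n^2}$.
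\end{lema}

\begin{proof}
Let $S\subset\mathcal C$. Call a path \emph{$S$-simple at $c\in S$} if there is $t\in(m,2m]$ such that the $t$-th step has main site $c$ and involves no other site of $S$, while the other steps involve no site of $S$. Let $Y_c$ be the total weight of these paths from $z$, and let $Z^S=\sum_{c\in S}Y_c$.

Fix $S$ and the variables $\omega_c$ with $c\notin S$. By (i), a path that is $S$-simple at $c$ persists, with the same weight, when the variables of $S\setminus\{c\}$ are changed. So $Y_c$ is a function of $\omega_c$ alone, and the $Y_c$ are independent.

We first bound each $Y_c$. At its distinguished time $t$ the path lies over $B(c,2\rho)$. Apply \eqref{e.apriori} to the first $t-m$ steps, Lemma~\ref{l.two}(1) to the next $m$ steps, and \eqref{e.apriori} to the rest. Summing over $t$ and using $P\ge0$, we get
\[
0\le Y_c\le\beta .
\]

Next we bound the sum of the expectations. Let $\overline\F$ be the IFS obtained by setting $\omega_c=0$ for all $c\in S$, and let $\overline Z_l$ be its sums. They do not depend on the remaining random variables. Before and after its distinguished step, an $S$-simple path is a path of $\overline\F$. For a given $t$, the initial parts have total weight at most $L^{2m}$. After each of them there are boundedly many choices of $(i,y^-)$, and the step has weight at most $1$. The final parts have total weight at most $\overline Z_{n-t}$, evaluated at the new state. By (ii), Lemma~\ref{l.two}(2), and \eqref{e.Lambda},
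\[
\sum_{c\in S}\mathbb E\,Y_c\le C\,m\,L^{2m}a^{-2d}e^{-\gamma(n-2m)}\le e^{-\gamma m}\le\beta
\]
for large $m$. As $e^x\le1+2x$ on $[0,1]$, independence gives
\begin{equation}\label{e.moment}
\mathbb E\exp(Z^S/\beta)\le\prod_{c\in S}\big(1+2\,\mathbb E\,Y_c/\beta\big)\le e^2 .
\end{equation}
The same bound holds after integration over the variables outside $S$.

Finally, choose $S$ at random, independently of $\omega$, by including each site independently with probability $1/n$. A path counted in $Z'$ involves at most $K'n$ sites. It is therefore $S$-simple with probability at least $n^{-1}(1-1/n)^{K'n}\ge c_0/n$. Hence $c_0Z'(z)/n\le\mathbb E_SZ^S$ for every $\omega$. Jensen's inequality and \eqref{e.moment} give $\mathbb E\exp\big(c_0Z'(z)/(n\beta)\big)\le e^2$, and the lemma follows from Markov's inequality.
\end{proof}

\subsubsection{Paths without a lonely step}

\begin{lema}\label{l.loops}
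For large $m$, every $\omega$, and every $z\in X$,
\[
Z''(z)\le n^2C_\epsilon^3\,e^{(P+\epsilon)n-\gamma m}+e^{(P+2\epsilon)n-\gamma m/9}.
\]
\end{lema}

\begin{proof}
Call two distinct times $t,t'\in[1,n]$ \emph{partners} if $d(y_t,y_{t'})\le(K+2)\rho$. In a path counted in $Z''$, every time in $(m,2m]$ has a partner.

Consider first the paths that have partners $t,t'$ with $t'-t\ge m$. Once the first $t$ steps are chosen, $y_{t'}$ is confined to a known ball of radius $\delta L^{-m}$. We apply Lemma~\ref{l.two}(1) to the $m$ steps ending at $t'$, and \eqref{e.apriori} to the other three pieces. Summing over $t$ and $t'$ gives the first term of the bound.

For the other paths, fix $R\ge2$, independent of $m$, so large that
\begin{equation}\label{e.R}
C_\epsilon^{1+n/R}\sum_{j\le2n/R}\binom{n+1}{j}\le e^{\epsilon n}\qquad\text{for all large }n .
\end{equation}
A \emph{loop} of a path is an interval of times $[t,t+l]$ with $l\ge R$ and $d(y_t,y_{t+l})\le\delta L^{-l}$. We claim that every interval $[t,t+2R]\subset(m,2m]$ meets a loop. If some time in it has a partner at distance $l\ge R$, then $l<m$ and the two partners bound a loop. If not, then for large $m$ Lemma~\ref{l.short} provides a loop starting at $t$.

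Select a longest loop, then a longest loop disjoint from those already selected, and so on. Every loop meets a selected loop that is at least as long. By the claim, every integer in $(m,2m-2R]$ lies within $l+2R\le3l$ of some selected loop of length $l$. Such a loop accounts for at most $7l+1\le8l$ integers. So the selected loops have total length at least $(m-2R)/8\ge m/9$, and there are at most $n/R$ of them.

Fix a family of disjoint intervals with these two properties, and consider the paths for which all of them are loops. Apply Lemma~\ref{l.two}(1) to each interval and \eqref{e.apriori} to each gap. These paths have total weight at most $C_\epsilon^{1+n/R}e^{(P+\epsilon)n-\gamma m/9}$. A family is determined by its set of endpoints, so \eqref{e.R} gives the second term of the bound.
\end{proof}

\subsubsection{End of the proof}

The systems $\F^\omega$ are uniformly bounded in $C^2$. Summation over one step is therefore a uniformly bounded operator on $C^1(X)$, and $\|Z_n\|_{C^1}\le C^n$. Hence there is a set $X_m\subset X$ of at most $e^{Cn}$ points, independent of $\omega$, such that $\max_XZ_n\le\max_{X_m}Z_n+e^{-\gamma m}$.

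For large $m$ we have $e^{Cn}e^{2-c_0n^2}<1$. By Lemma~\ref{l.lonely}, some $\omega$ satisfies $Z'\le n^3\beta$ on all of $X_m$. Recall that $P\ge0$ and $2\epsilon n=\gamma m/20$, and note that $1/9-1/20>1/20$. Together with Lemma~\ref{l.loops}, this gives
\[
\max_XZ_n\le e^{Pn-\gamma m/20}=e^{(P-c_q)n}
\]
for large $m$. Thus $P(\F^\omega)\le P-c_q$. Since $h$ tends to the identity in $C^q$ as $m\to\infty$, the proposition is proved. \qed

\section{Attractors and stationary measures}\label{s.measures}

We now show that every virtually expanding IFS satisfies Theorem~\ref{mt.finite}. For one smooth covering map, the essential estimate is due to Tsujii \cite{T3}. We give a direct proof, since we need it for several $C^2$ maps, with locally uniform constants, and in the presence of a hole.

\subsection{A Lasota--Yorke inequality}

We use four standard facts; see \cite{DPV} for the first two.
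\begin{itemize}
\item[(a)] The inclusion $H^s\subset L^2$ is compact. Consequently $\|\psi\|_2\le\epsilon[\psi]+C_\epsilon\|\psi\|_1$ for every $\epsilon>0$.
\item[(b)] On $\mathbb R^d$, $[u]^2$ is a constant multiple of $\int|\eta|^{2s}|\hat u(\eta)|^2d\eta$.
\item[(c)] For finitely many Lipschitz functions $f_j$,
\[
\sum_j[f_j\psi]^2\le2\max\Big(\sum_jf_j^2\Big)[\psi]^2+C\|\psi\|_2^2 .
\]
If $\sum_jf_j^2=1$, then also $[\psi]^2\le2\sum_j[f_j\psi]^2+C\|\psi\|_2^2$.
\item[(d)] Let $\Phi$ be a $2$-bi-Lipschitz map between open subsets of $M$ or $\mathbb R^d$, and let $u$ be supported in a fixed compact subset of its image. Then $[u\circ\Phi]^2\le C_M[u]^2+C\|u\|_2^2$, where $C_M$ depends only on $M$.
\end{itemize}
For (c), write $f\psi(x)-f\psi(y)=f(x)(\psi(x)-\psi(y))+(f(x)-f(y))\psi(y)$. For (d), change variables in the double integral; the pairs with a point outside the domain contribute $O(\|u\|_2^2)$.

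Given a smooth function $\varphi\colon M\to[0,1]$, put $\cL_\varphi\psi\eqdef\cL(\varphi\psi)$.

\begin{lema}\label{l.LY}
There is $C_0=C_0(M,s)$ such that, for every $\F\in\cV^r$, every $\varphi$, and every $n\ge1$,
\[
[\cL_\varphi^n\psi]^2\le C_0\,(\max Z_n)\,[\psi]^2+C\|\psi\|_2^2\qquad\text{for all }\psi\in H^s .
\]
The constant $C$ depends on $n$ and $\varphi$, and is uniform in a $C^2$-neighbourhood of $\F$.
\end{lema}

\begin{proof}
We write $\lesssim$ for inequality up to a factor depending only on $M$ and $s$ and an additive term $C\|\psi\|_2^2$. Cover $M$ by finitely many small balls $B_j$, with centres $x_j$ and a common radius. Take smooth functions $f_j\ge0$ supported in $B_j$ with $\sum_jf_j^2=1$.

Fix $j$. Let $\tau$ range over the inverse branches on $2B_j$ of the maps $T_w$, $|w|=n$, for which $\tau(B_j)$ meets $U$. Put $p_\tau=p_w$ and $D_\tau=D\tau(x_j)$. If the radius is small enough, then:
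\begin{itemize}
\item these branches account for all the preimages in $U$ of points of $B_j$;
\item the backward orbit from $x_j$ to $\tau(x_j)$ stays in $\{\chi=1\}$;
\item $|\det D\tau|\le2|\det D_\tau|$, and $\Phi_\tau=\tau\circ\exp_{x_j}\circ D_\tau^{-1}$ is $2$-bi-Lipschitz.
\end{itemize}
We can therefore write
\[
(f_j\,\cL_\varphi^n\psi)\circ\exp_{x_j}=\sum_\tau p_\tau|\det D_\tau|\;u_\tau\circ D_\tau,
\qquad u_\tau=(f_\tau\psi)\circ\Phi_\tau,
\]
where $f_\tau$ is Lipschitz, is supported in $\tau(B_j)$, and satisfies $0\le f_\tau\le2f_j\circ T_w$.

The Fourier transform of this sum is $\sum_\tau p_\tau\hat u_\tau(\eta_\tau)$, where $\eta_\tau=(D_\tau^*)^{-1}\eta$. By the Cauchy--Schwarz inequality,
\[
|\eta|^{2s}\Big|\sum_\tau p_\tau\hat u_\tau(\eta_\tau)\Big|^2
\le\Big(\sum_\tau p_\tau|\det D_\tau|\frac{|\eta|^{2s}}{|\eta_\tau|^{2s}}\Big)
\Big(\sum_\tau\frac{p_\tau\,|\eta_\tau|^{2s}}{|\det D_\tau|}|\hat u_\tau(\eta_\tau)|^2\Big).
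\]
The first factor is at most $Z_n(x_j,\eta/|\eta|)$. Integrating, with $d\eta=|\det D_\tau|\,d\eta_\tau$, and using (b) and (d), we get
\[
[f_j\,\cL_\varphi^n\psi]^2\lesssim(\max Z_n)\sum_\tau p_\tau[f_\tau\psi]^2 .
\]
For given $j$ and $w$ the branches have disjoint images. Hence $\sum_{j,\tau}p_\tau f_\tau^2\le4\sum_wp_w\sum_jf_j^2\circ T_w=4$. Summing over $j$ and using both parts of (c) proves the lemma.
\end{proof}

\subsection{Spectral decomposition}

We will use the following theorem of Lasota, Li, and Yorke \cite{LLY}. Let $\cL$ be a positive operator on $L^1$ that preserves integrals. Suppose that the orbit of every probability density approaches one fixed compact subset of $L^1$. Then there are probability densities $g_1,\dots,g_N$ with pairwise disjoint \emph{carriers} $A_j=\{g_j>0\}$, a permutation $\sigma$, and a bounded projection $\Pi$ onto the span of the $g_j$, such that
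\begin{equation}\label{e.LLY}
\cL g_j=g_{\sigma(j)}\qquad\text{and}\qquad\|\cL^n(\psi-\Pi\psi)\|_1\to0\quad\text{for all }\psi\in L^1 .
\end{equation}

\begin{prop}\label{p.spectral}
Let $\F$ be virtually expanding. Then \eqref{e.LLY} holds on $L^1(U)$ with $g_j\in H^s$, and the operators $\cL^n(\mathrm{Id}-\Pi)$ tend to zero exponentially in the norm of $H^s$. The number $N=N(\F)$ is locally bounded. The condition $N(\F)=1$ is open and implies exponential stability.
\end{prop}

\begin{proof}
The operator $\cL$ does not increase the $L^1$ norm, and $\max Z_n\to0$. By Lemma~\ref{l.LY} and (a), $\cL$ is bounded on $H^s$, and $\|\cL^{n_0}\psi\|_{H^s}\le\frac12\|\psi\|_{H^s}+C\|\psi\|_1$ for some $n_0$. Iterating, we find $C_1$ and $\lambda<1$ such that
\begin{equation}\label{e.LY}
\|\cL^n\psi\|_{H^s}\le C_1\lambda^n\|\psi\|_{H^s}+C_1\|\psi\|_1\qquad\text{for all }n\ge0,
\end{equation}
uniformly in a neighbourhood of $\F$. The closed ball of radius $C_1$ of $H^s$ is compact in $L^1$. It attracts every probability density in $H^s$, and hence every probability density on $U$. So \eqref{e.LLY} holds and the $g_j$ lie in this ball. Their mutual $L^1$ distances equal $2$, which bounds $N$.

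The convergence in \eqref{e.LLY} is uniform on the unit ball of $H^s$, by compactness. Given $\epsilon>0$, there is thus $n$ such that $\|\cL^n\psi\|_1\le\epsilon\|\psi\|_{H^s}$ on the invariant subspace $H^s\cap\ker\Pi$. On this subspace \eqref{e.LY} gives
\[
\|\cL^{n'+n}\psi\|_{H^s}\le(2C_1^2\lambda^{n'}+C_1\epsilon)\|\psi\|_{H^s}.
\]
The factor is less than $1/4$ for suitable $\epsilon$ and $n'$, which proves exponential decay.

If $N=1$, then $\Pi\psi=g_1\int\psi$, so $\F$ is exponentially stable and $\ker\Pi$ consists of the functions of mean zero. The operator $\cL^n$ depends on $\F$ continuously in the strong topology of $L^1$. So for nearby systems the last two inequalities hold on functions of mean zero, with $2\epsilon$ in place of $\epsilon$. Hence $N=1$ for these systems too.
\end{proof}

From now on, relations between measurable sets are understood modulo null sets. By \eqref{e.LLY},
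\begin{equation}\label{e.carriers}
T_i(A_j)\subset A_{\sigma(j)}\qquad\text{for all }i\text{ and }j .
\end{equation}
Since $N$ is locally bounded, one integer $\kappa$ satisfies $\sigma^\kappa=\mathrm{id}$ for all systems near $\F$.

\subsection{Proof of Theorem~\ref{mt.finite}}

By Theorem~\ref{mt.virtual} it is enough to consider a virtually expanding $\F$. Item (3) follows from Proposition~\ref{p.spectral}. By \eqref{e.LLY}, the stationary densities form a simplex whose vertices are the averages of the $g_j$ over the cycles of $\sigma$. The corresponding measures $\mu_1,\dots,\mu_l$ are extremal also among all stationary measures, so they are ergodic. This proves (1).

Let $\Theta(\xi,x)=(\xi_1\xi_2\dots,T_{\xi_0}(x))$ be the skew product on $\Sigma_k^+\times U$, and let $G$ be the set of pairs $(\xi,x)$ that satisfy (2). Then $\Theta^{-1}(G)=G$. Each measure $\mfb\times\mu_j$ is ergodic for $\Theta$, see \cite[Chapter I]{Ki}, and each $T_i$ maps $\supp(\mu_j)$ into itself. So Birkhoff's theorem gives $(\mfb\times\mu_j)(G)=1$. Finally,
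\[
(\mfb\times\vol|_U)(G)=\Big(\mfb\times\frac1n\sum_{t<n}\mathfrak T^t(\vol|_U)\Big)(G).
\]
The averages converge in total variation to a combination of the $\mu_j$ of total mass $\vol(U)$. Hence $G$ has full measure. \qed

\section{Asymptotic stability}\label{s.stability}

By Proposition~\ref{p.spectral}, the stability statements in Theorems~\ref{mt.sink} and~\ref{mt.conservative} reduce to the density of virtually expanding systems with $N=1$.

\subsection{Proof of Theorem~\ref{mt.sink}}

Let $b$ be a global sink of $T_w$. As $JT_w(b)<1$, some letter of $w$, say $k$, satisfies $\min_{\overline U}JT_k<1$. Then \eqref{e.volume} shows that $k\ge2$ and that $\F_0=(T_1,\dots,T_{k-1})$ is volume-expanding for the weights $p_i/(1-p_k)$. After a small perturbation we may assume that $\F_0$ and $\F$ are virtually expanding and that $\F$ is unicyclic. From here on we perturb only $T_k$. Fix a period $\kappa$ that is valid for $\F_0$ and for all systems near $\F$.

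Let $\cL_0$ be the operator of $\F_0$ and let $E_1,\dots,E_{N_0}$ be its carriers. Let $W_\alpha$ be the set of points of $U$ sent into $E_\alpha$ by some composition of maps of $\F_0$ whose length is a multiple of $\kappa$.

\begin{lema}\label{l.W}
The sets $W_\alpha$ cover almost all of $U$. For every small perturbation of $T_k$, each $W_\alpha$ meets at most one carrier $A_j$ of the full IFS in positive measure.
\end{lema}

\begin{proof}
Let $E=U\setminus\bigcup_\alpha W_\alpha$. The functions $\cL_0^{\kappa n}1_E$ vanish on all the $E_\alpha$. By \eqref{e.LLY} they tend to zero in $L^1$, so $\vol(E)=0$.

Suppose that $\vol(A_j\cap W_\alpha)>0$. Then $\vol(A_j\cap E_\alpha)>0$ by \eqref{e.carriers}. The functions $\cL_0^{\kappa n}1_{A_j\cap E_\alpha}$ vanish outside $A_j\cap E_\alpha$, and converge to a positive multiple of the density with carrier $E_\alpha$. Hence $E_\alpha\subset A_j$, and this determines $j$.
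\end{proof}

Since $\F$ is unicyclic, the orbit of $b$ along $w$ winds around a simple cycle. Replacing $w$ by the word of that cycle, of which it is a power, we may assume that the points of this orbit are distinct. Let $c$ be one of them at which $T_k$ is applied. Replace $T_k$ by $T_k\circ g_{c,v}$, where $v\in\mathbb R^d$ is a small constant vector field and the support of $g_{c,v}$ avoids the other points of the cycle.

Let $G_v$ be the perturbed map $T_w$ and $b(v)$ its sink. At $v=0$ the derivative $\partial_vG_v(b)$ is invertible, and hence so is $Db(0)=(\mathrm{Id}-DG_0(b))^{-1}\partial_vG_v(b)$. On a small ball $V$ of parameters, the maps $v\mapsto G_v^n(y)$ converge in $C^1$ to the embedding $b(\cdot)$, uniformly in $y\in\overline U$. Approximating $1_{W_\alpha}$ in $L^1$ by continuous functions, we obtain
\[
\int_V\int_U\big|1_{W_\alpha}(G_v^{\kappa n}(y))-1_{W_\alpha}(b(v))\big|\,dy\,dv\to0\qquad\text{for every }\alpha .
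\]
So for almost every $v$ there is $\alpha$ such that $b(v)\in W_\alpha$ and, along a subsequence, the volume of $\{y\in U\colon G_v^{\kappa n}(y)\notin W_\alpha\}$ tends to zero. Every carrier $A_j$ of the perturbed IFS has positive volume and is mapped into itself by the local diffeomorphism $G_v^\kappa$. Hence every $A_j$ meets $W_\alpha$ in positive measure, and $N=1$ by Lemma~\ref{l.W}.

It remains to identify the support. By \cite[Proposition 3.5]{MD}, $\overline{\At}$ is the smallest fixed point of the Barnsley--Hutchinson operator, so $\overline{\At}\subset\supp(\mu)$. For almost every $v$, the point $b(v)\in\At$ satisfies Theorem~\ref{mt.finite}(2) for $\F_0$. The closed invariant set $\overline{\At}$ then carries an absolutely continuous probability $\nu$. It also carries all the measures $\mathfrak T^n\nu$, and therefore their limit $\mu$. \qed

\subsection{Proof of Theorem~\ref{mt.conservative}}

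Let $\mathcal U\subset\cV^r_{\vol}$ be open and non-empty. By Theorem~\ref{mt.virtual} we may assume that it consists of virtually expanding systems. Choose $\F\in\mathcal U$ with $N(\F)$ minimal, and suppose that $N(\F)\ge2$. We will contradict this by a perturbation in one small ball.

Let $T_1$ be non-invertible. As $\cL1=1$, the carriers form a partition of $M$ and $g_j=1_{A_j}/\vol(A_j)$. So \eqref{e.carriers} becomes $T_i^{-1}(A_{\sigma(j)})=A_j$. The same holds for every system in $\mathcal U$.

Let $\Gamma$ be the set of points all of whose neighbourhoods meet at least two carriers in positive measure. It is non-empty because $M$ is connected, and $T_1^{-1}(\Gamma)=\Gamma$. A point of $\Gamma$ has a preimage different from itself, and this preimage is not fixed by $T_1$. Taking one more preimage, we find $b\in\Gamma$ such that $T_1(b)$ is not fixed by $T_1$.

\begin{lema}\label{l.hole}
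There is $c_1>0$ such that for every $n$ there is a smooth $\varphi\colon M\to[0,1]$, vanishing near $b$, with $\cL_\varphi^n1\ge c_1$.
\end{lema}

\begin{proof}
Since $\cL1=1$, the numbers $p_i/JT_i(y)$ are the transition probabilities of a Markov chain $(y_t)$ along backward orbits. Let $u(x)$ be the probability that the chain started at $x$ visits $b$ at some time $t\ge1$. Let $\theta<1$ be the left-hand side of \eqref{e.volume}. Each word provides at most one backward orbit ending at $b$, so $y_t=b$ has probability at most $\theta^t$. If $\sum_{t>t_1}\theta^t\le1/2$, it follows that $u\le1/2$ outside the finite set $\{T_w(b)\colon|w|\le t_1\}$.

In particular $F=\{u=1\}$ is finite, and $T_1^{-1}(F)\subset F\cup\{b\}$. If $F\ne\emptyset$, counting preimages forces $F=\{x\}$ and $T_1^{-1}(x)=\{x,b\}$. This contradicts the choice of $b$. Therefore $\sup u\le1-2c_1$ for some $c_1>0$.

Fix $n$. The inverse branches are continuous and $M$ is compact. So there is a neighbourhood of $b$ that the chain avoids at times $1,\dots,n$ with probability at least $c_1$, from any starting point. It suffices to take $\varphi=1$ outside this neighbourhood.
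\end{proof}

Choose a multiple $n$ of $\kappa$ with $2c_1^{-2}C_0\max Z_n\le1/2$. Take $\varphi$ as in the lemma, vanishing on a ball $B$ around $b$, and consider the space
\[
\mathcal E\eqdef\{\psi\in H^s\colon\cL_\varphi^n\psi=\psi\,\cL_\varphi^n1\}.
\]
The function $1/\cL_\varphi^n1$ is Lipschitz and at most $1/c_1$. By (c) and Lemma~\ref{l.LY}, every $\psi\in\mathcal E$ satisfies $[\psi]^2\le\frac12[\psi]^2+C\|\psi\|_2^2$. By (a), $\mathcal E$ has finite dimension. It therefore contains only finitely many indicator functions, since all of them are measurable with respect to the finite algebra generated by a maximal independent family of them.

Let $h=g_{b,v}$ be supported in $B$, with $v$ a small constant vector field, and let $\F'=(T_i\circ h)_i\in\mathcal U$. A carrier $A'$ of $\F'$ is invariant under all compositions of $\kappa$ maps of $\F'$. The two systems agree along orbits that avoid $B$, so $1_{A'}\in\mathcal E$. Thus $A'$ belongs to a finite list that does not depend on $v$.

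A member of this list that is not invariant under some $T_w$ with $|w|=\kappa$ remains non-invariant for all small $v$. So for small $v$ we have $\cL^\kappa1_{A'}=1_{A'}$, and $A'$ is a union of carriers of $\F$. By the minimality of $N(\F)$, the two systems have the same carriers.

It follows that $h^{-1}(A_j)=(T_1\circ h)^{-1}(A_{\sigma(j)})$ is a carrier. As $h$ is close to the identity, this carrier is $A_j$. Near $b$, each $A_j$ is thus invariant under all small translations, so each $1_{A_j}$ is almost everywhere constant there. This contradicts $b\in\Gamma$. Hence $N(\F)=1$, and the theorem is proved. \qed

\section{Examples}\label{s.examples}

\begin{example}[Conservative maps with arbitrary fibre dynamics]
Let $g$ be any volume-preserving $C^r$ diffeomorphism of a closed connected manifold $Y$, and let $T(x,y)=(2x,g(y))$ on $S^1\times Y$. If $g$ is not ergodic, neither is $T$, so the exceptional set in Theorem~\ref{mt.conservative} is not empty. The map $g$ may have both KAM tori and periodic points with multipliers much larger than $2$. In all cases, $T$ is a $C^r$ limit of stably ergodic, exponentially mixing conservative maps.
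\end{example}

\begin{example}[A volume-expanding IFS with a global sink]\label{ex.sink}
Let $U=S^1\times(-1,1)$ be an annulus in a flat torus, and let $T_1(x,y)=(3x,y/2)$ on $\overline U$. This map expands area, but all its orbits converge to a circle. So the exceptional set in Theorem~\ref{mt.finite} is not empty either.

Now let $T_2$ be a smooth contracting embedding of $\overline U$ into a small disc in $U$. For small $p_2$ the pair $(T_1,T_2)$ satisfies \eqref{e.volume} and has a global sink. By Theorem~\ref{mt.sink} it is approximated by exponentially stable IFSs for which $\overline{\At}$ has positive area.
\end{example}

\begin{remark}\label{r.null}
In Example~\ref{ex.sink} the set $\St$ is not empty. Nevertheless, $\mfb(\St)=0$ for every IFS in $\cV^r$, so our stability results are not caused by shrinking of the phase space. To see this, let $U_n=T_{\xi_{n-1}}\circ\dots\circ T_{\xi_0}(\overline U)$. On $\overline U$, each $T_i$ is at most $Q$-to-one for some $Q$, and is injective on sets of diameter less than some $\delta>0$. Hence
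\[
\int\log\frac{\vol(U_{n+1})}{\vol(U_n)}\,d\mfb\ge\sum_ip_i\log\min_{\overline U}JT_i-\mfb\big(\mathrm{diam}\,U_n\ge\delta\big)\log Q .
\]
The sum is positive by \eqref{e.volume} and Jensen's inequality. If $\mfb(\St)=1$, the last term tends to zero, because reversing a word does not change its probability. This is impossible, since $\vol(U_n)\le1$. As $\mfb(\St)$ is either $0$ or $1$, see \cite[Section 2.2.1]{MD}, it is $0$.
\end{remark}

\end{document}
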